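\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{nnthm}{Theorem}
\theoremstyle{definition}
\newtheorem*{nndef}{Definition}
\newtheorem*{nnsrem}{Side remarks}
\newenvironment{pf}{\par\medskip\noindent\textbf{Proof:}\par\noindent}{\par\nopagebreak\hfill\textbf{End of proof.}\par\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\quat}{\mathbb H}
\newcommand{\Hi}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\spg}{\mathrm{Sp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Uniformly bounded property (T) for $\spg(n,1)$]{The exact threshold for uniformly bounded\\ property (T) and fixed points of $\spg(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how far a Hilbert space representation of $\spg(n,1)$, or of one of its lattices, can be from unitary before property (T) and the fixed point property fail. For both properties the critical value of the uniform bound is $(\sqrt n+\sqrt{n-1})^2$ if $n\geq3$, and $(11+4\sqrt7)/3$ if $n=2$. The proof uses a picture of the principal series, obtained by a partial Fourier transform, in which a parabolic subgroup acts unitarily and the norm of the inversion can be computed.
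\end{abstract}

\maketitle

\section{Introduction}

\noindent Kazhdan's property (T) has two standard forms. A unitary representation with almost invariant vectors has a non-zero invariant vector, and an affine isometric action on a Hilbert space has a fixed point. We are interested in how much distortion these statements tolerate. For a representation $\pi$ of a locally compact group $\Gamma$ on a Hilbert space, put $|\pi|=\sup_g\Vert\pi(g)\Vert$. All representations and actions are strongly continuous. Define:
\begin{itemize}
\item $c_T(\Gamma)$, the infimum of $|\pi|$ over the representations that have almost invariant vectors but no non-zero invariant vector;
\item $c_F(\Gamma)$, the infimum of $|\pi|$ over the linear parts of affine actions without fixed point.
\end{itemize}
For Kazhdan groups these numbers exceed $1$, by Fisher and Margulis \cite{FM}. For simple Lie groups of higher rank with finite centre they are infinite (\cite{Op}, \cite{LS}). Nowak \cite{No1} obtained explicit lower bounds for $c_F$ under spectral conditions; see also his survey \cite{No2}. Vergara \cite{Ve} studied $c_T$ under the name $c_{\rm ub}$ and proved that, for countable groups, it is an invariant of the group von Neumann algebra. To our knowledge, neither number has been computed for any group for which it lies strictly between $1$ and $\infty$. We solve this problem for $G=\spg(n,1)$, $n\geq2$, and its lattices.

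\medskip
\noindent Two lines of earlier work make these groups the natural test case.

\medskip
\noindent First, $G$ has property (T) by Kostant \cite{Ko}, yet Cowling \cite{Co} showed that its spherical principal series are uniformly bounded for parameters arbitrarily close to that of the trivial representation. The behaviour of the bounds at this end of the series is the subject of Dooley's paper \cite{Do}, from which Vergara deduced that $c_T(G)$ is finite.

\medskip
\noindent Second, Shalom showed in unpublished work that $c_F(G)$ is finite, and Nishikawa \cite{Ni} constructed proper affine actions of $G$ with uniformly bounded linear part. This is the model case of Shalom's conjecture on uniformly Lipschitz actions of hyperbolic groups (see \cite{No1}, and \cite{GZ} for recent work). The best possible Lipschitz constant was not known.

\medskip
\noindent The plan is the following:
\begin{itemize}
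\item Section 2: a partial Fourier transform diagonalises the invariant Hermitian form of the spherical principal series. The absolute value of this form is a Hilbert norm preserved by a parabolic subgroup.
\item Section 3: we compute the norm of the inversion, one $\spg(n-1)\times\spg(1)$-type at a time (Theorem \ref{thm-bounds}).
\item Section 4: we show that no representation with a non-trivial cocycle has a smaller bound (Theorem \ref{thm-rigid}).
\end{itemize}

\begin{nnthm}[Main results]
Let $n\geq2$ and let $\Gamma$ be $\spg(n,1)$ or a lattice in $\spg(n,1)$. Set
$$c_2=\frac{11+4\sqrt7}{3},\qquad c_n=\big(\sqrt n+\sqrt{n-1}\big)^2\quad(n\geq3).$$
\begin{enumerate}
\item The group $\Gamma$ has a proper affine action on a Hilbert space whose linear part satisfies $|\pi|\leq c_n$. For every $c>c_n$, it has a representation with $|\pi|\leq c$ that has almost invariant vectors and no non-zero invariant vector.
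\item Let $\pi$ be a representation of $\Gamma$ on a Hilbert space $\Hi$ with $|\pi|<c_n$. Then every affine action with linear part $\pi$ has a fixed point, and $\Hi/\Hi^\Gamma$ has no almost invariant vectors.
\end{enumerate}
In particular $c_T(\Gamma)=c_F(\Gamma)=c_n$.
\end{nnthm}

\noindent The two cases are covered by the single formula
\begin{equation}\label{eq-kappa}
\tfrac12\big(c_n+c_n^{-1}\big)=\kappa_n,\qquad \kappa_n=\max\Big\{2n-1,\ 1+\frac{4n}{3}\Big\}.
\end{equation}
Here $2n-1$ is the Cowling--Haagerup constant of $G$ \cite{CH}. As we recall it, \cite{Ve} quotes from \cite{Do} the value $2n-1$ itself as an upper bound for $c_T(G)$. That value is incompatible with our theorem. The side remarks in Section 4 give a short argument, independent of our computations, showing that the principal series cannot achieve it.

\medskip
\noindent Let us say where the method comes from. Mendousse \cite{Me}, following \cite{KOP}, studies degenerate principal series of $\spg(n,\C)$ in a \emph{non-standard picture}, obtained by a partial Fourier transform on a Heisenberg group. Distinguished vectors become Bessel functions there, and they are organised by a left action of a compact symplectic group and a right action of $\spg(1)$. We apply this strategy to $\spg(n,1)$. The eigenvalues in Proposition \ref{prop-diag} are due to Cowling (\cite{Co}, see also \cite{CH}). Norms invariant under a parabolic subgroup appear in \cite{Co}, \cite{Do} and, for $\mathrm{SL}(2,\R)$, in \cite{ACD}. The Gaussian integrals of Section 3.1 are modelled on the ladder representations of $\mathrm U(2,2)$ \cite{MT}, and the limit argument of Section 4.3 adapts a classical one for unitary representations (see \cite{Sh2}).

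\section{Non-standard picture and an invariant norm}

\noindent We write $m=n-1$, $d=2n-2$ and $\rho=2n+1$. The parameter $\alpha$ lies in $[0,\frac14]$ unless stated otherwise. Hilbert spaces are complex; real ones can be complexified without changing $|\pi|$.

\subsection{Non-compact picture and quaternionic Heisenberg group}
We regard quaternions as complex matrices $\left(\begin{smallmatrix}a&-\bar b\\ b&\bar a\end{smallmatrix}\right)$, so that $\bar q=q^*$, $\operatorname{tr}q=2\re q$ and $\det q=|q|^2$. A vector $z\in\quat^m$ is then a complex $d\times2$ matrix.

The group $G$ acts on the right vector space $\quat^{n+1}$ and preserves
$$\langle x,y\rangle=\bar x_0y_n+\bar x_ny_0-2\sum_{i=1}^m\bar x_iy_i.$$
Let $K\simeq\spg(n)\times\spg(1)$ be a maximal compact subgroup. For $s\in\R$, let $I_s$ be the space of smooth functions on the non-zero null vectors such that $f(xq)=|q|^{-2s}f(x)$. The group $G$ acts on $I_s$ by left translation.

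Let $N=\quat^m\times\im\quat$, with the law $(z,t)(z',t')=(z+z',t+t'+2\im z^*z')$. We identify $x=(z,t)$ with the null vector $(\zeta,z,1)$, where
$$\zeta=\zeta(x)=|z|^2+t.$$
Then $\langle x,x'\rangle=\zeta(x^{-1}x')$. The stabiliser $Q=MAN$ of the line through $(1,0,0)$ acts on $N$ by left translations, by the dilations $\delta_r(z,t)=(\sqrt r\,z,rt)$, and by
$$(z,t)\longmapsto(uz\bar q,\,qt\bar q),\qquad(u,q)\in M=\spg(m)\times\spg(1).$$
The involution $w\in G$ that exchanges $x_0$ and $x_n$ commutes with $M$. It induces the inversion $\iota:(\zeta,z)\mapsto(\zeta^{-1},z\zeta^{-1})$, and acts on $I_s$ by
\begin{equation}\label{eq-w}
wf=|\zeta|^{-2s}\,f\circ\iota.
\end{equation}
We use the following standard facts (see \cite{Kn}, Chapter VII, and \cite{Co}):
\begin{itemize}
\item $G=Q\cup QwQ$, and the Jacobian of $\iota$ is $|\zeta|^{-2\rho}$;
\item the pairing $\int_N\mu\bar f$ on $I_{\rho-s}\times I_s$ is $G$-invariant;
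\item elements of $I_s$ are $O\big((1+|\zeta|)^{-2s}\big)$ on $N$, and every Schwartz function on $N$ belongs to $I_s$.
\end{itemize}

Put $C_\alpha=2^{d-1}\pi^{-2n}\,\Gamma(1+\alpha)\Gamma(2n-\alpha)/\Gamma(\rho-2\alpha)$. For $\alpha>0$, the Knapp--Stein operator
$$T_\alpha\mu(x')=\frac{C_\alpha}{\alpha}\int_N|\langle x,x'\rangle|^{-2\alpha}\mu(x)\,dx$$
intertwines $I_{\rho-\alpha}$ with $I_\alpha$. For $\alpha=0$, we set
$$T_0\mu(x')=-C_0\int_N\log|\langle x,x'\rangle|^2\,\mu(x)\,dx.$$
This operator intertwines $\{\mu\in I_\rho:\int\mu=0\}$ with $I_0/\C$. In both cases let $V_\alpha$ be the image of $T_\alpha$. Since the kernels are real and symmetric,
$$J(T_\alpha\mu,f)=\int_N\mu\bar f$$
defines a non-degenerate $G$-invariant Hermitian form on $V_\alpha$.

\subsection{The partial Fourier transform}
We transform in the central variable only:
$$\F f(z,\lambda)=(2\pi)^{-3/2}\int_{\im\quat}f(z,t)\,e^{i\lambda\cdot t}\,dt.$$
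We always restrict $\F f$ to $\lambda\neq0$, so that $\F$ is defined on $I_0/\C$.

For $\omega\in\C^2\setminus\{0\}$, define $\lambda=\lambda(\omega)$ by $\omega^*t\,\omega=i\lambda\cdot t$ for all $t\in\im\quat$. This is the Hopf map. Its fibres are the circles $e^{i\theta}\omega$, it satisfies $|\lambda|=|\omega|^2$, and it sends $d\omega$ to $\frac\pi4\,d\lambda/|\lambda|$. Given $\omega$, we use
$$\xi=z\omega\in\C^d$$
as a coordinate on $\quat^m$. We have
\begin{equation}\label{eq-xi}
\omega^*\zeta\,\omega=|\xi|^2+i\lambda\cdot t,\qquad\lambda\cdot\im z^*z'=\im\xi^*\xi',\qquad d\xi=|\lambda|^d\,dz.
\end{equation}
For each $\lambda$, the space $L^2(\quat^m)\simeq L^2(\C^d)$ is the sum of the Landau levels $E_k$, $k\geq0$, of Proposition \ref{prop-landau}. They do not depend on the choice of $\omega$ above $\lambda$. Let $\Pi_k$ be the orthogonal projections. Finally put
$$\gamma_k=\frac{(\alpha-1)_k}{(2n-\alpha)_k},\qquad(a)_k=a(a+1)\cdots(a+k-1).$$
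Thus $\gamma_0=1$ and $-1\leq\gamma_k\leq0$ for $k\geq1$. We have $\gamma_k=0$ exactly when $\alpha=0$ and $k\geq2$.

\begin{prop}\label{prop-diag}
For $\mu$ in the domain of $T_\alpha$,
\begin{align}
\F T_\alpha\mu&=|\lambda|^{2\alpha-\rho}\sum_k\gamma_k\,\Pi_k\F\mu,\label{eq-diag}\\
J(T_\alpha\mu,T_\alpha\mu)&=\sum_k\gamma_k\int|\lambda|^{2\alpha-\rho}\,\Vert\Pi_k\F\mu(\cdot,\lambda)\Vert^2\,d\lambda.\label{eq-form}
\end{align}
The sum of the absolute values of the terms of (\ref{eq-form}) is at most a constant times $\sup_N\big|(1+|\zeta|)^{2\rho-2\alpha}\mu\big|^2$.
\end{prop}

\begin{pf}
Let first $\alpha>0$. By Proposition \ref{prop-bessel}, for $z\neq0$,
\begin{gather*}
|\zeta|^{-2\alpha}=\frac{1}{(2\pi)^3\,\Gamma(\alpha)}\int|\lambda|^{2\alpha-3}\,h_\alpha(|\lambda||z|^2)\,e^{-i\lambda\cdot t}\,d\lambda,\\
h_\alpha(u)=2\pi^{3/2}(2u)^{3/2-\alpha}K_{3/2-\alpha}(u).
\end{gather*}
As $h_\alpha>0$, taking absolute values under the integral gives $|z|^{-4\alpha}$, which is locally integrable. So Fubini's theorem applies. By (\ref{eq-xi}), $T_\alpha$ becomes, for each $\lambda$, the twisted convolution with $h_\alpha(|\xi|^2)$, multiplied by $C_\alpha|\lambda|^{2\alpha-\rho}/\Gamma(1+\alpha)$.

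The eigenvalue of this twisted convolution on $E_k$ is holomorphic in $0<\re\alpha<\rho/2$. For $1<\alpha<\rho/2$, Propositions \ref{prop-bessel} and \ref{prop-landau} show that it equals
$$\frac{2^{4-2\alpha}\pi^{d+2}}{\Gamma(\alpha-1)}\int_1^\infty\frac{(v-1)^{k+\alpha-2}}{(v+1)^{k+d+2-\alpha}}\,dv=2^{1-d}\pi^{2n}\,\frac{\Gamma(\rho-2\alpha)}{\Gamma(2n-\alpha)}\,\gamma_k.$$
Analytic continuation gives (\ref{eq-diag}).

For a function $h$, write $(z,t)=x^{-1}x'$ and set
$$B_h(\lambda)=\iint\mu(x)\overline{\mu(x')}\,h(|\lambda||z|^2)\,e^{-i\lambda\cdot t}\,dx\,dx'.$$
The same computation gives $J(T_\alpha\mu,T_\alpha\mu)=\int\Theta_\alpha(\lambda)\,d\lambda$, where
$$\Theta_\alpha(\lambda)=\frac{C_\alpha|\lambda|^{2\alpha-3}B_{h_\alpha}(\lambda)}{(2\pi)^3\,\Gamma(1+\alpha)}=|\lambda|^{2\alpha-\rho}\sum_k\gamma_k\Vert\Pi_k\F\mu(\cdot,\lambda)\Vert^2$$
is integrable. The term $k=0$ is a constant times $|\lambda|^{2\alpha-3}B_h(\lambda)$ with $h(u)=e^{-u}$. It is integrable near $0$ because $\mu\in L^1$, and at infinity because $\mu\in L^2$. The other terms all have the same sign. This proves (\ref{eq-form}). The sum of the absolute values is twice the term $k=0$ minus the total, which gives the stated bound.

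Now let $\mu\in I_\rho$ have integral zero. The above used only the decay of $\mu$, so it applies to $\mu$ for every $\alpha\in\,]0,\frac14]$. We may subtract $1$ from the kernel, so $T_\alpha\mu\to T_0\mu$ pointwise as $\alpha\to0$, with a uniform logarithmic bound. We may also subtract $h(0)$ from the kernel in $B_h$. Since $|\zeta|\mu\in L^1$, this gives $B_h(\lambda)=O(|\lambda|)$, uniformly over functions $h$ with given supremum and Lipschitz bounds. This applies to $e^{-u}$ and to the $h_\alpha$, $0\leq\alpha\leq\frac14$. Hence $\Theta_\alpha$ and its term $k=0$ are uniformly $O(|\lambda|^{-2})$ near $0$. For $|\lambda|\geq1$ they are bounded by $\Vert\F\mu(\cdot,\lambda)\Vert^2$. Dominated convergence gives all the assertions for $\alpha=0$.
\end{pf}

\subsection{Action of the parabolic subgroup}

\begin{nndef}
The carrying space $\Hi_\alpha$ of the \emph{non-standard picture} consists of the measurable functions $\varphi(z,\lambda)$, square integrable in $z$, such that $\Pi_k\varphi=0$ whenever $\gamma_k=0$ and
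$$\Vert\varphi\Vert^2=\sum_{\gamma_k\neq0}\frac1{|\gamma_k|}\int|\lambda|^{\rho-2\alpha}\,\Vert\Pi_k\varphi(\cdot,\lambda)\Vert^2\,d\lambda<\infty.$$
We denote by $\Hi_\alpha^+$ the part of level $0$, by $\Hi_\alpha^-$ its orthogonal complement, and by $\Vert\varphi\Vert_\pm$ the norms of the two components of $\varphi$.
\end{nndef}

By Proposition \ref{prop-diag}, $\F$ maps $V_\alpha$ into $\Hi_\alpha$ and
\begin{equation}\label{eq-krein}
J(f,f)=\Vert\F f\Vert_+^2-\Vert\F f\Vert_-^2.
\end{equation}
As $J$ is non-degenerate, this map is injective. We identify $f$ with $\F f$ and extend $J$ to $\Hi_\alpha$ by (\ref{eq-krein}).

\begin{prop}\label{prop-Q}
The space $V_\alpha$ is dense in $\Hi_\alpha$. The group $Q$ acts unitarily and preserves $\Hi_\alpha^\pm$. For $\alpha=0$, its commutant is spanned by the projections onto $\Hi_0^+$ and $\Hi_0^-$.
\end{prop}

\begin{pf}
If $\F\mu$ is a test function supported in $\lambda\neq0$, then $\mu$ is in the domain of $T_\alpha$ and $J(T_\alpha\mu,\varphi)=\int\F\mu\;\bar\varphi$ for $\varphi\in\Hi_\alpha$. This gives density.

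The group $N$ acts in each fibre by twisted translations, which preserve the levels. An element $(u,q)\in M$ acts by $(\xi,\omega)\mapsto(u\xi,q\omega)$. The group $A$ acts by $f\mapsto r^\alpha f\circ\delta_r$, which rescales $\lambda$ and leaves $\xi$ unchanged; the weight $|\lambda|^{\rho-2\alpha}$ makes it unitary.

An operator commuting with the centre of $N$ is decomposable over $\lambda$, and $MA$ is transitive on $\lambda\neq0$. So an operator commuting with $Q$ is determined by its value in one fibre, where it commutes with $\spg(m)\ltimes N$. For $\alpha=0$ the fibre is $E_0\oplus E_1\simeq E_0\otimes(\C\oplus\C^d)$. Here $N$ acts irreducibly on $E_0$, and $\spg(m)$ acts irreducibly and non-trivially on $\C^d$. By Schur's lemma the commutant has dimension $2$.
\end{pf}

\section{$M$-type structure and the norm of the inversion}

\noindent Since $G=Q\cup QwQ$, it remains to find the norm of $w$. As $w$ preserves $J$, we shall only need its compression to $\Hi_\alpha^+$.

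\subsection{Vectors of level zero}
Let $p$ be a holomorphic polynomial on $\C^d$, homogeneous of degree $\ell$. Let $a$ be a function on $\C^2$ with $a(e^{i\theta}\omega)=e^{-i\ell\theta}a(\omega)$. When the integral converges, we set
$$f_{p,a}(z,t)=\int_{\C^2}e^{-\omega^*\zeta\omega}\,p(z\omega)\,a(\omega)\,d\omega.$$
By (\ref{eq-xi}), $\F f_{p,a}$ is a fixed multiple of $|\omega|^{-2}a(\omega)\,p(\xi)e^{-|\xi|^2}$, which has level $0$.

\begin{prop}\label{prop-fourier}
Let $a$ be a Schwartz function and $\hat a(\omega)=\pi^{-2}\int e^{\omega^*\eta-\eta^*\omega}a(\eta)\,d\eta$. Then $f_{p,a}\circ\iota=|\zeta|^2f_{p,\hat a}$ for $z\neq0$.
\end{prop}

\begin{pf}
The Hermitian part of $\zeta$ is $|z|^2>0$. So, for $H$ entire of exponential type,
$$\pi^{-2}\int e^{-\omega^*\zeta\omega+\omega^*\eta}H(\omega)\,d\omega=(\det\zeta)^{-1}H(\zeta^{-1}\eta).$$
Take $H(\omega)=e^{-\eta^*\omega}p(z\omega)$ and integrate against $a(\eta)$.
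\end{pf}

Let $\mathrm H^{j,j+\ell}$ be the space of harmonic polynomials on $\C^2$ of degree $j$ in $\omega$ and $j+\ell$ in $\bar\omega$. For $Y\in\mathrm H^{j,j+\ell}$ and $\phi\in C_c^\infty(0,\infty)$, we write
$$\sigma=j+\frac\ell2,\qquad r=|\omega|^2,\qquad Y^\circ=r^{-\sigma}Y,\qquad f_\phi=f_{p,\;\phi(r)r^{-2}Y^\circ}.$$
The function $f_\phi$ is a Schwartz function with integral zero. Let $p$ and $Y$ run through orthogonal bases, for the measure $e^{-2|\xi|^2}d\xi$ and for the measure of $S^3$ respectively. We call $(p,Y)$ a \emph{block}. By Plancherel's formula we can normalise each block so that
\begin{equation}\label{eq-norms}
\int_Nf_\phi\overline{f_\psi}=\int_0^\infty\phi\bar\psi\,r^{-\rho}\,\frac{dr}r,\qquad\Vert f_\phi\Vert^2=\int_0^\infty|\phi|^2r^{-2\alpha}\,\frac{dr}r.
\end{equation}

We have $f_\psi\in V_\alpha$, and more precisely
\begin{equation}\label{eq-preimage}
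f_\psi=T_\alpha f_{\psi_1},\qquad\psi_1=r^{\rho-2\alpha}\psi.
\end{equation}
Indeed, by (\ref{eq-diag}) the difference is a bounded function whose transform is supported in $\lambda=0$. It is thus independent of $t$. As it lies in $I_\alpha$, it is constant, and it is zero if $\alpha>0$.

Put $\tilde\phi(s)=\int_0^\infty\phi(r)r^{-s}\,dr/r$. Let $\mathcal D\subset V_\alpha$ be the span of the $f_\phi$ with $\tilde\phi(0)=0$, over all blocks. The theory of spherical harmonics on $S^3$ shows that $\mathcal D$ is dense in $\Hi_\alpha^+$; the condition $\tilde\phi(0)=0$ does no harm because this functional is unbounded.

For fixed $\phi$, the map $p\otimes Y\mapsto f_\phi$ is $M$-equivariant. The $M$-modules attached to the pairs $(\ell,j)$ are irreducible and pairwise inequivalent (see \cite{Me}, Section 2). Since $w$ commutes with $M$, distinct blocks are orthogonal for the form $J(w\,\cdot,\cdot)$ as well as for the inner product.

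\subsection{Homogeneous vectors}
Fix a block. For $\re s>0$ and $z\neq0$, let $F_s$ be given by the integral defining $f_\phi$, with $\phi(r)=r^s$. Then
\begin{equation}\label{eq-mellin}
\int_0^\infty f_\phi(\delta_rx)\,r^s\,\frac{dr}r=\tilde\phi(s)F_s(x).
\end{equation}
Let $\Sigma=\{|\zeta|=1\}$, with the measure $dy$ for which $dx=r^{\rho-1}dr\,dy$ when $x=\delta_ry$. The inversion preserves $\Sigma$, its measure and the function $|z|$ on it, and $\iota\delta_r=\delta_{1/r}\iota$. Parseval's formula along each ray gives, for $a,b>0$,
\begin{equation}\label{eq-parseval}
\int_N|\zeta|^{a+b-\rho}f_\phi\overline{f_\psi}=\frac1{2\pi}\int_\R\tilde\phi(a+i\tau)\,\overline{\tilde\psi(b+i\tau)}\,(F_{a+i\tau},F_{b+i\tau})_\Sigma\,d\tau.
\end{equation}

For $0<\re s<2$, write $r^{s-2}Y^\circ=\Gamma(\sigma+2-s)^{-1}\int_0^\infty v^{\sigma+1-s}\,Ye^{-vr}\,dv$. Propositions \ref{prop-fourier} and \ref{prop-hecke} then give the functional equation
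\begin{equation}\label{eq-functional}
F_s\circ\iota=g(s)\,F_{2-s}\ \text{ on }\Sigma,\qquad g(s)=(-1)^j\,\frac{\Gamma(\sigma+s)}{\Gamma(\sigma+2-s)}.
\end{equation}
In the rest of this section, $C$ denotes constants that depend only on $n$.

\begin{prop}\label{prop-growth}
Put $L(s)=1+\sigma+|\im s|$. For $1\leq\re s\leq\rho+1$, we have $\Vert F_s\Vert_\Sigma\leq C\,L(s)^{\re s-\rho/2}$.
\end{prop}

\begin{pf}
We first prove the estimate on the lines $\re s=\rho/2+2k$, for $k=0$ and $k=n$. With $r=|\lambda|$ and $u=r|z|^2$, we have
$$\F f_\phi=r^{-3}\phi(r)\,u^{\ell/2}e^{-u}\,Z(z/|z|,\lambda/r),$$
where $Z$ is a polynomial of degree at most $\ell+j$ in its second variable. Multiplication by $|\zeta|^2$ becomes
$$|z|^4-\Delta_\lambda=r^{-2}\big(u^2-\vartheta^2-\vartheta-\Delta_{S^2}\big),\qquad\vartheta=r\partial_r.$$
So $\F(|\zeta|^{2k}f_\phi)$ is a fixed linear combination of terms
$$r^{-3-2k}\,(\vartheta^a\phi)\;u^b(u\partial_u)^c\big(u^{\ell/2}e^{-u}\big)\;\Delta_{S^2}^eZ,\qquad a+b+c+2e\leq2k.$$
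In $L^2$ norm, each $\Delta_{S^2}$ costs a factor at most $(\ell+j)(\ell+j+1)$. Each $u$ or $u\partial_u$ costs at most $C(1+\ell)$, by the moments of the measure $u^{d+\ell-1}e^{-2u}du$. Hence
$$\int_N|\zeta|^{4k}|f_\phi|^2\leq C\int_\R L(s)^{4k}\,|\tilde\phi(s)|^2\,d\tau,\qquad s=\tfrac\rho2+2k+i\tau.$$
Compare with (\ref{eq-parseval}) and let $|\tilde\phi|^2$ concentrate at one point of the line. Fatou's lemma gives $\Vert F_s\Vert_\Sigma\leq CL(s)^{2k}$ at that point.

Next, (\ref{eq-functional}) continues $F_s$ meromorphically to the left. Put
$$B(s)=\frac{(\sigma+s)_{n+1}}{(\sigma+s+n+1)^{n+1}}.$$
On the strip $2-\rho/2\leq\re s\leq\rho/2+2n$, the function $B(s)F_s$ is holomorphic and $|B|\leq C$. Also $|B|\geq1/C$ where $\re s\geq1$. Where $\re s\leq1$, Stirling's formula gives $|B(s)g(s)|\leq CL(s)^{2\re s-2}$. Using the case $k=0$ on the left edge and $k=n$ on the right edge, we get on both
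$$\Vert B(s)F_s\Vert_\Sigma\leq CL(s)^{\re s-\rho/2}.$$
Given $s_0$, take a unit vector $h\in L^2(\Sigma)$ supported away from $z=0$. The function
$$e^{(s-s_0)^2}\,L(s_0)^{\rho/2-s}\,B(s)\,(F_s,h)_\Sigma$$
is holomorphic and bounded in the strip. It is bounded by $C$ on the edges, since $(L(s)/L(s_0))^{\pm1}\leq1+|\im(s-s_0)|$. The three lines theorem gives the estimate at $s_0$.
\end{pf}

\subsection{Compression of the inversion}
By Proposition \ref{prop-growth}, the function
$$S(\alpha,\tau)=\big(F_{2-\alpha+i\tau},\,F_{\rho-\bar\alpha+i\bar\tau}\big)_\Sigma$$
is holomorphic for complex $\alpha,\tau$ with $|\alpha|<\frac12$ and $|\im\tau|<\frac12$. Put
$$R(\alpha,\tau)=g(\alpha-i\tau)\,S(\alpha,\tau).$$
For real $\tau$ and $|\alpha|<\frac12$, the same proposition and Stirling's formula give
\begin{equation}\label{eq-Rbound}
|R(\alpha,\tau)|\leq C\,\frac{1+\sigma+|\tau|}{|\sigma+\alpha-i\tau|}.
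\end{equation}

Let $0<\alpha\leq\frac14$. By (\ref{eq-w}) and (\ref{eq-preimage}),
$$J(wf_\phi,f_\psi)=\int_\Sigma\int_0^\infty r^{-\alpha}f_\phi(\delta_{1/r}\iota y)\;\overline{r^{\rho-\alpha}f_{\psi_1}(\delta_ry)}\;\frac{dr}r\,dy.$$
Parseval's formula, (\ref{eq-mellin}) and (\ref{eq-functional}) turn this into
\begin{equation}\label{eq-multiplier}
J(wf_\phi,f_\psi)=\frac1{2\pi}\int_\R R(\alpha,\tau)\,\tilde\phi(\alpha-i\tau)\,\overline{\tilde\psi(\alpha+i\tau)}\,d\tau.
\end{equation}
If $\tilde\phi(0)=0$, then (\ref{eq-Rbound}) and dominated convergence extend (\ref{eq-multiplier}) to $\alpha=0$. In view of (\ref{eq-norms}), for $0\leq\alpha\leq\frac14$ we obtain
\begin{equation}\label{eq-sup}
\kappa(\alpha):=\sup_{\substack{f,f'\in\mathcal D\\ \Vert f\Vert=\Vert f'\Vert=1}}|J(wf,f')|=\sup_{\ell,\,j,\ \tau\in\R\setminus\{0\}}|R(\alpha,\tau)|.
\end{equation}
The next computation is the heart of the paper.

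\begin{prop}\label{prop-value}
For real $\tau\neq0$,
\begin{align}
S(0,\tau)&=\tau^2+\sigma(\sigma+1)+n\ell+(2n-1)\,i\tau,\label{eq-S}\\
|R(0,\tau)|^2&=\frac{\big(\tau^2+\sigma(\sigma+1)+n\ell\big)^2+(2n-1)^2\tau^2}{\big(\tau^2+\sigma(\sigma+1)\big)^2+\tau^2}.\label{eq-R}
\end{align}
Consequently $\kappa(0)=\kappa_n$.
\end{prop}

\begin{pf}
We compute the component of level $0$ of $|\zeta|^2f_{p,a}$, for $a\in C_c^\infty(\C^2\setminus\{0\})$. Put $\omega'=(-\bar\omega_2,\bar\omega_1)$ and
\begin{gather*}
\Phi=e^{-\omega^*\zeta\omega}p(z\omega),\qquad\Phi'=e^{-\omega^*\zeta\omega}\,dp_{z\omega}(z\omega'),\\
\square=\sum_i\partial_{\omega_i}\partial_{\bar\omega_i},\qquad\mathcal E=1+\sum_i\bar\omega_i\partial_{\bar\omega_i},\qquad\mathcal X=\omega_1\partial_{\bar\omega_2}-\omega_2\partial_{\bar\omega_1}.
\end{gather*}
With $\chi=\omega^*\zeta\omega$ and $\chi'=(\omega')^*\zeta\omega$, we have $r\zeta\omega=\chi\omega+\chi'\omega'$. We also have $\zeta^2=2|z|^2\zeta-|\zeta|^2$ and $\mathcal X\omega'=-\omega$. Differentiation gives
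\begin{gather*}
\square\Phi=2|z|^2(\chi-1)\Phi-r|\zeta|^2\Phi-r^{-1}(\ell\chi\Phi+\chi'\Phi'),\\
\mathcal E\Phi=(1-\chi)\Phi,\qquad\mathcal X\Phi'=-\chi'\Phi'-\ell\Phi.
\end{gather*}
Therefore
$$r|\zeta|^2\Phi=-\square\Phi-\big(2|z|^2-\ell r^{-1}\big)\mathcal E\Phi+r^{-1}\mathcal X\Phi'.$$
The transposes of $\mathcal E$ and $\mathcal X$ are $-\mathcal E$ and $-\mathcal X$. Integrating against $a/r$, we find
\begin{multline*}
|\zeta|^2f_{p,a}=\int\Phi\,\Big(-\square(a/r)+2|z|^2\,\mathcal E(a/r)-\ell\,\mathcal E(a/r^2)\Big)\,d\omega\\
-\int\Phi'\,\mathcal X(a/r^2)\,d\omega.
\end{multline*}
Both integrands are invariant under $\omega\mapsto e^{i\theta}\omega$, so we can apply $\Pi_0$ for each $\omega$, using Proposition \ref{prop-landau}(3). We have $z\omega'=\Omega\bar\xi$ for a constant antisymmetric matrix $\Omega$. Since $\sum\Omega_{ab}\partial_a\partial_bp=0$, the term $\Phi'$ projects to $0$. The term $2|z|^2\Phi=2r^{-1}|\xi|^2\Phi$ projects to $(d+\ell)r^{-1}\Phi$. Now
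\begin{align*}
\mathcal E(r^sY^\circ)&=\big(s+1+\tfrac\ell2\big)\,r^sY^\circ,\\
\square(r^sY^\circ)&=(s-\sigma)(s+\sigma+1)\,r^{s-1}Y^\circ.
\end{align*}
So the component of level $0$ of $|\zeta|^2f_\phi$ is $f_{D\phi}$, where $D\phi=q(r\partial_r)(r^{-2}\phi)$ and
\begin{align*}
q(s)&=-(s-1-\sigma)(s+\sigma)+(d+\ell)\big(s+\tfrac\ell2\big)-\ell\big(s-1+\tfrac\ell2\big)\\
&=\sigma(\sigma+1)+n\ell+(2n-1)s-s^2.
\end{align*}
Thus $\int_N|\zeta|^2f_\phi\overline{f_\psi}=\int_Nf_{D\phi}\overline{f_\psi}$, with $\widetilde{D\phi}(i\tau)=q(i\tau)\tilde\phi(2+i\tau)$. Comparing (\ref{eq-norms}) with (\ref{eq-parseval}) for $(a,b)=(2,\rho)$, we get $S(0,\tau)=q(i\tau)$, which is (\ref{eq-S}). Formula (\ref{eq-R}) follows from
$$|g(-i\tau)|^{-2}=(\tau^2+\sigma^2)\big(\tau^2+(\sigma+1)^2\big)=\big(\tau^2+\sigma(\sigma+1)\big)^2+\tau^2.$$

For $\ell\geq1$ we have $\ell/(\sigma(\sigma+1))\leq4/(\ell+2)\leq4/3$. Comparing the numerator and the denominator of (\ref{eq-R}) term by term gives $|R(0,\tau)|\leq\kappa_n$ in every block. As $\tau\to0$, the value $|R(0,\tau)|$ tends to $2n-1$ for $(\ell,j)=(0,0)$, and to $1+4n/3$ for $(\ell,j)=(1,0)$.
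\end{pf}

\begin{prop}\label{prop-limit}
The number $\kappa(\alpha)$ is finite, and $\limsup_{\alpha\to0}\kappa(\alpha)\leq\kappa_n$.
\end{prop}

\begin{pf}
For $\alpha>0$, finiteness follows from (\ref{eq-Rbound}). Fix a small $\varepsilon>0$. If $\sigma+|\tau|\geq\varepsilon$, then by (\ref{eq-Rbound}) the function $R(\cdot,\tau)$ is holomorphic and bounded by $C/\varepsilon$ on the disc $|\alpha|\leq\varepsilon/2$. The Schwarz lemma gives
$$|R(\alpha,\tau)|\leq\kappa_n+C\alpha/\varepsilon^2\qquad(0\leq\alpha\leq\varepsilon/2).$$

There remains the case $\sigma=0$, $|\tau|<\varepsilon$. Here $F_s$ is $M$-invariant, so on $\Sigma$ it depends only on $|z|$, and $F_s\circ\iota=F_s$. For $\alpha>0$, formula (\ref{eq-functional}) then gives $R(\alpha,0)=(F_\alpha,F_{\rho-\alpha})_\Sigma$. This number is $1$, by (\ref{eq-norms}) and (\ref{eq-parseval}). The function $U=(\alpha-i\tau)R$ is holomorphic near $(0,0)$, and we now know that
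$$U(\alpha,0)=\alpha,\qquad U(0,\tau)=\frac{\Gamma(1-i\tau)}{\Gamma(2+i\tau)}\big((2n-1)i\tau+\tau^2\big).$$
So $U=\alpha+(2n-1)i\tau+O(\alpha^2+\tau^2)$, and $|R(\alpha,\tau)|\leq2n-1+C(\alpha+\varepsilon)$. Let $\alpha$, and then $\varepsilon$, tend to $0$.
\end{pf}

\subsection{From the compression to uniform bounds}

\begin{thm}\label{thm-bounds}
For $0\leq\alpha\leq\frac14$, the action of $G$ on $V_\alpha$ extends to a representation $\pi_\alpha$ on $\Hi_\alpha$, and
$$|\pi_\alpha|=\Vert\pi_\alpha(w)\Vert=\kappa(\alpha)+\sqrt{\kappa(\alpha)^2-1}.$$
In particular $|\pi_0|=c_n$ and $\limsup_{\alpha\to0}|\pi_\alpha|\leq c_n$.
\end{thm}

\begin{pf}
For a unit vector $f'\in\mathcal D$, we have $\Vert wf'\Vert_+^2-\Vert wf'\Vert_-^2=1$. By (\ref{eq-sup}), $\kappa(\alpha)$ is the supremum of $\Vert wf'\Vert_+$ over these vectors. So we can write $\kappa(\alpha)=\cosh\theta$ with $\theta\geq0$, and $\Vert wf'\Vert_-\leq\sinh\theta$. For any $f\in V_\alpha$,
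$$\Vert wf\Vert_+=\sup_{f'}|J(f,wf')|\leq\cosh\theta\,\Vert f\Vert_++\sinh\theta\,\Vert f\Vert_-.$$
Hence
\begin{align*}
\Vert wf\Vert^2&=2\Vert wf\Vert_+^2-J(f,f)\\
&\leq\cosh2\theta\,\Vert f\Vert^2+2\sinh2\theta\,\Vert f\Vert_+\Vert f\Vert_-\leq e^{2\theta}\Vert f\Vert^2.
\end{align*}
So $w$ extends to $\Hi_\alpha$, with norm $c\leq e^\theta$.

Let $\epsilon$ be the operator equal to $\pm1$ on $\Hi_\alpha^\pm$. Since $w$ is an involution preserving $J$, we have
\begin{equation}\label{eq-adjoint}
w^*=\epsilon w\epsilon.
\end{equation}
Thus $H=w^*w$ satisfies $\epsilon H\epsilon=H^{-1}$, and its spectrum lies in $[c^{-2},c^2]$. For $f'$ as above,
$$2\Vert wf'\Vert_+^2-1=(Hf',f')=\tfrac12\big((H+H^{-1})f',f'\big)\leq\tfrac12(c^2+c^{-2}).$$
Taking the supremum gives $c\geq e^\theta$.

Since $G=Q\cup QwQ$ and $Q$ acts unitarily, the whole action extends, with $|\pi_\alpha|=c$. The orbit maps of vectors of $V_\alpha$ are continuous by the bound in Proposition \ref{prop-diag}, so $\pi_\alpha$ is strongly continuous. The last sentence follows from (\ref{eq-kappa}) and Propositions \ref{prop-value} and \ref{prop-limit}.
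\end{pf}

\section{Harmonic cocycles and fixed points}

\noindent An affine action with linear part $\pi$ has the form $v\mapsto\pi(g)v+b(g)$, where $b$ is a continuous cocycle: $b(gh)=b(g)+\pi(g)b(h)$. We fix a compact generating neighbourhood $G_0$ of the identity in $G$. We also fix a $K$-bi-invariant probability measure $\nu$ on $G$ whose density is smooth, compactly supported and positive on $G_0$.

\subsection{The extremal actions}
Let $\mu_0\in I_\rho$ be the $K$-fixed vector of integral $1$, and put
$$b_0(g)=T_0(g\mu_0-\mu_0).$$
This is a continuous cocycle for $\pi_0$. View $\mu_0$ as the $K$-invariant probability measure on the sphere $G/Q$. Represent the points of this sphere by null vectors of length $1$ for a $K$-invariant Euclidean norm. The kernel $-\log|\langle x,y\rangle|^2$ is then bounded below and tends to $+\infty$ at the diagonal. Its integral against $\mu_0$ is constant. Therefore
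$$\Vert b_0(g)\Vert^2\geq J\big(b_0(g),b_0(g)\big)=-C_0\iint\log|\langle x,y\rangle|^2\,d(g\mu_0)\,d(g\mu_0)+\text{const}.$$
As $g\to\infty$, every weak limit of $g\mu_0$ is a point mass, so the right-hand side tends to infinity. The affine action is thus proper, and so is its restriction to a lattice.

For $\alpha>0$, the space $V_\alpha$ contains the $K$-fixed vector $e_\alpha(x)=\Vert x\Vert^{-2\alpha}$, because the kernel of $T_\alpha$ is positive. This vector is an eigenvector of $\pi_\alpha(\nu)$, and the eigenvalue tends to $1$ as $\alpha\to0$. Given $c>c_n$, Theorem \ref{thm-bounds} provides a sequence $\alpha_i\to0$ of positive numbers for which $\pi=\bigoplus\pi_{\alpha_i}$ satisfies $|\pi|\leq c$. By Proposition \ref{prop-ub}(3), $\pi$ has almost invariant vectors.

Suppose that $v\in\Hi_\alpha$ is fixed by a lattice $\Gamma$. The function $g\mapsto(\pi_\alpha(g)v,v)$ on $G/\Gamma$ is bounded and continuous. By the Riemann--Lebesgue lemma, its translates by the centre of $N$ tend to $0$ pointwise at infinity. They all have the same $L^1$ norm, so the function vanishes and $v=0$.

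This proves the first part of the Main results theorem.

\subsection{A lower bound for harmonic cocycles}

\begin{nndef}
A cocycle $b$ of $G$ is \emph{harmonic} if it vanishes on $K$ and $\int_Kb(kg)\,dk=0$ for all $g\in G$.
\end{nndef}

Such a cocycle is a function on $G/K$ with the mean value property. It is therefore smooth and annihilated by the Laplace--Beltrami operator. The cocycle $b_0$ is harmonic, since the $K$-average of $g\mu_0$ is $\mu_0$.

\begin{prop}\label{prop-harmonic}
If a representation $(\pi,\Hi)$ of $G$ has a non-zero harmonic cocycle $b$, then $|\pi|\geq c_n$.
\end{prop}

\begin{pf}
We may assume that $|\pi|<\infty$ and that $b(G)$ spans a dense subspace of $\Hi$. By Proposition \ref{prop-ub}(1), we may also assume that $Q$ acts unitarily.

The representation $\pi_0$ is irreducible. Indeed, by Proposition \ref{prop-Q}, the only non-trivial closed $Q$-invariant subspaces of $\Hi_0$ are $\Hi_0^\pm$. If $w$ preserved one of them, it would preserve the other, its $J$-orthogonal, and would be unitary; but $\Vert\pi_0(w)\Vert>1$. In particular $b_0(G)$ spans a dense subspace.

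Let $\mathfrak p$ be the complexified tangent space of $G/K$ at the origin. It is an irreducible $K$-module, in which the stabiliser of a unit tangent vector fixes only a line. The differential of $b$ at the origin is a $K$-map $\mathfrak p\to\Hi$. It is non-zero, since otherwise the cocycle relation would make $b$ constant. So it has a continuous $K$-equivariant left inverse $P:\Hi\to\mathfrak p$. Define $P_0:\Hi_0\to\mathfrak p$ in the same way.

Both $P\circ b$ and $P_0\circ b_0$ are $K$-equivariant harmonic maps $G/K\to\mathfrak p$. By the maximum principle and analyticity, such a map is determined by its value at one point of the unit sphere, and this value lies in a fixed line. So these maps form a space of dimension at most $1$. As our two maps have the same non-zero differential at the origin, they are equal.

It follows that the closed subspace
$$\mathcal G=\big\{(f,v)\in\Hi_0\times\Hi\ :\ J(f,b_0(g))=(v,b(g))\ \text{ for all }g\in G\big\}$$
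is non-zero. Put $\check\pi(g)=\pi(g^{-1})^*$. By the cocycle relation, $\mathcal G$ is invariant under $\pi_0\oplus\check\pi$. Both cocycles span dense subspaces, so $\mathcal G$ is the graph of a closed injective operator $T$. The domain of $T$ is non-zero and invariant, hence dense.

Since $Q$ acts unitarily on both sides, the self-adjoint operator $T^*T$ commutes with $\pi_0(Q)$. By Proposition \ref{prop-Q}, $S=(T^*T)^{1/2}$ is a positive scalar on each of $\Hi_0^\pm$. So $T$ is bounded, and $S$ is invertible and commutes with $\epsilon$. From $\Vert Tf\Vert=\Vert Sf\Vert$ and $Tw=\check\pi(w)T$, we get $\Vert SwS^{-1}\Vert\leq|\pi|$. Finally, by (\ref{eq-adjoint}), $c_n^2=\Vert w\Vert^2$ is the spectral radius of $\epsilon w\epsilon w$. Therefore
$$c_n^2\leq\Vert S\epsilon w\epsilon wS^{-1}\Vert\leq\Vert SwS^{-1}\Vert^2\leq|\pi|^2.$$
\end{pf}

\subsection{From harmonic cocycles to fixed points}

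\begin{thm}\label{thm-rigid}
Let $\Gamma$ be $G$ or a lattice in $G$, and let $(\pi,\Hi)$ be a representation of $\Gamma$ with $|\pi|<c_n$. Then every cocycle is a coboundary, and $\Hi/\Hi^\Gamma$ has no almost invariant vectors.
\end{thm}

\begin{pf}
Suppose first that $\Gamma=G$. The subspace $\Hi^G$ has a closed invariant complement by Proposition \ref{prop-ub}(2). It carries no non-zero cocycle because $G$ is perfect. So we may assume $\Hi^G=0$.

Let $Z$ be the Banach space of cocycles that vanish on $K$, with the norm $\sup_{G_0}\Vert b\Vert$. Every cocycle is cohomologous to an element of $Z$, since $K$ has a fixed point. Define bounded operators
\begin{align*}
\partial&:\Hi^K\to Z,&\partial v(g)&=\pi(g)v-v,\\
\beta&:Z\to\Hi^K,&\beta b&=\int b\,d\nu.
\end{align*}
Then $\beta\partial=\pi(\nu)-1$ on $\Hi^K$.

We claim that $\partial\beta$ is bounded below on $Z$. If not, there are unit vectors $b_i\in Z$ with $\partial\beta b_i\to0$. The cocycles
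$$b_i'(g)=(b_i+\partial\beta b_i)(g)=\int b_i(gh)\,d\nu(h)-\int b_i\,d\nu$$
are uniformly bounded and equicontinuous on compact sets, because $\nu$ is smooth. Their norms tend to $1$, and $\partial\beta b_i'\to0$. They define a non-zero continuous cocycle $b$ in an ultrapower of $\Hi$, which vanishes on $K$ and satisfies $\partial\beta b=0$.

On the closed span of $b(G)$ we obtain a continuous representation $\pi'$ with $|\pi'|\leq|\pi|$. As above, $b$ has no component along the invariant vectors, so $\pi'$ has no non-zero invariant vector. Hence $\beta b=0$. Let $\nu_g$ be the $K$-bi-invariant probability measure on $KgK$, and let $v_g=\int b\,d\nu_g=\int_Kb(kg)\,dk$. Bi-invariant measures commute under convolution, so
$$\beta b+\pi'(\nu)v_g=\int b\,d(\nu*\nu_g)=\int b\,d(\nu_g*\nu)=v_g+\pi'(\nu_g)\beta b.$$
Thus $\pi'(\nu)v_g=v_g$, and $v_g=0$ by Proposition \ref{prop-ub}(2). So $b$ is harmonic, which contradicts Proposition \ref{prop-harmonic}. The claim is proved.

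For $v\in\Hi^K$, the claim gives, with suitable constants,
$$\Vert\beta\partial v\Vert\leq C_1\Vert\partial v\Vert\leq C_2\Vert(\partial\beta)^2\partial v\Vert\leq C_3\Vert(\beta\partial)^2v\Vert.$$
So $\beta\partial$ is bounded below on its range. This range is dense by the mean ergodic theorem, since $\pi(\nu)$ is power bounded and fixes no non-zero vector. Hence $\beta\partial$ is invertible. For $b\in Z$, the cocycle $b-\partial(\beta\partial)^{-1}\beta b$ is killed by $\beta$, so it vanishes by the claim. Thus $b$ is a coboundary.

Now let $\Gamma$ be a lattice and $b$ a cocycle; we may assume $\Hi$ separable. Since $\pi$ is uniformly bounded, $\Vert b(\gamma)\Vert$ grows at most linearly in the word length. With $\gamma(g,x)$ as in Proposition \ref{prop-lattice}, the formula
$$(g\cdot F)(gx)=\pi\big(\gamma(g,x)\big)F(x)+b\big(\gamma(g,x)\big)$$
defines an affine action of $G$ on $L^2(G/\Gamma;\Hi)$. It is measurable, hence continuous, and its linear part is bounded by $|\pi|$. So it has a fixed point. In the usual description of the induced action, this is a $\Gamma$-equivariant measurable map $G\to\Hi$ invariant under left translations. It is essentially constant, and its value is fixed by the affine action of $\Gamma$.

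In both cases the coboundary map is a bounded bijection from $\Hi/\Hi^\Gamma$ onto the Banach space of all cocycles. Its inverse is bounded by the open mapping theorem, which excludes almost invariant vectors.
\end{pf}

This proves the second part of the Main results theorem.

\begin{nnsrem}\
\begin{itemize}
\item An isometric action on a Banach space at Banach--Mazur distance $D$ from a Hilbert space gives representations with $|\pi|$ at most $D+\varepsilon$. So $\Gamma$ has the fixed point property on every such space with $D<c_n$. The norm $\sup_g\Vert\pi_0(g)\,\cdot\Vert$ shows that this fails for $D=c_n$.
\item Here is the independent check announced in the introduction. Let $\pi$ be uniformly bounded with $\dim\Hi^K=1$, and let $\varphi$ be its spherical function. Make $Q$ unitary, and let $\Lambda$ be the norm of the projection $E=\int_K\pi(k)\,dk$. Then $\varphi|_{AN}$ has Fourier--Stieltjes norm at most $\Lambda$, so $\varphi$ has Herz--Schur norm at most $\Lambda$ (\cite{CH}, Proposition 1.6). For a unit vector $v$ with $\Vert Ev\Vert=\Lambda$,
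\begin{align*}
\qquad|\pi|^2\geq\int_K\Vert\pi(k)v\Vert^2dk&=\Lambda^2+\int_K\Vert\pi(k)(v-Ev)\Vert^2dk\\
&\geq\Lambda^2+\frac{(\Lambda-1)^2}{|\pi|^2}.
\end{align*}
If the functions $\varphi$ vanish at infinity and tend to $1$ locally uniformly, then $\liminf\Lambda\geq2n-1$ (\cite{CH}, \cite{HK}). Hence $\liminf|\pi|>2n-1$.
\item We do not treat $F_{4(-20)}$, the other rank one group with property (T). Its invariant form is positive on more than one level, so the compression to level $0$ no longer determines the norm of the inversion.
\end{itemize}
\end{nnsrem}

\section{Appendix: special functions and standard facts}

\noindent The first formula below follows from writing $(a^2+|t|^2)^{-\alpha}$ as a superposition of Gaussians. For the others see \cite{Er}, Chapter VII.

\begin{prop}[Modified Bessel functions]\label{prop-bessel}
For $a,\alpha>0$ and $t\in\R^3$,
$$(a^2+|t|^2)^{-\alpha}=\frac{2\pi^{3/2}}{(2\pi)^3\,\Gamma(\alpha)}\int_{\R^3}\Big(\frac{2a}{|\lambda|}\Big)^{3/2-\alpha}K_{3/2-\alpha}(a|\lambda|)\,e^{-i\lambda\cdot t}\,d\lambda.$$
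Moreover $K_{-s}=K_s$, $(u^sK_s)'=-u^sK_{s-1}$, and for $s>-\frac12$,
$$K_s(u)=\frac{\sqrt\pi\,(u/2)^s}{\Gamma(s+\frac12)}\int_1^\infty e^{-uv}(v^2-1)^{s-1/2}\,dv.$$
\end{prop}

\noindent The next statement is the theory of special Hermite expansions \cite{Th}. The twisted convolution of $\varphi$ with $h(|\xi|^2)$ is
$$\xi'\longmapsto\int_{\C^d}\varphi(\xi)\,h(|\xi'-\xi|^2)\,e^{2i\im\xi^*\xi'}\,d\xi.$$

\begin{prop}[Landau levels]\label{prop-landau}
There is an orthogonal decomposition $L^2(\C^d)=\bigoplus_{k\geq0}E_k$, in which $E_0\oplus\dots\oplus E_k$ is the closure of the space of products of $e^{-|\xi|^2}$ by polynomials of degree at most $k$ in $\bar\xi$.
\begin{enumerate}
\item Twisted translations and $\mathrm U(d)$ preserve each $E_k$. Twisted translations act irreducibly on $E_0$. Moreover $E_1\simeq E_0\otimes\C^d$, where the second factor is trivial under translations and is the standard module of $\mathrm U(d)$.
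\item Twisted convolution with an integrable radial function is a scalar on each $E_k$. For $e^{-v|\xi|^2}$, $v>0$, the scalar is $\pi^d(v-1)^k/(v+1)^{k+d}$.
\item For a holomorphic polynomial $p$, we have $\Pi_0\big(2\bar\xi_a\,p\,e^{-|\xi|^2}\big)=(\partial_ap)\,e^{-|\xi|^2}$.
\end{enumerate}
\end{prop}

\begin{prop}[Hecke's identity]\label{prop-hecke}
Let $Y\in\mathrm H^{j,j+\ell}$ and $v>0$. For the transform of Proposition \ref{prop-fourier}, the image of $Ye^{-v|\omega|^2}$ is $(-1)^jv^{-2-2\sigma}\,Ye^{-|\omega|^2/v}$.
\end{prop}

\begin{prop}[Uniformly bounded representations]\label{prop-ub}
Let $(\pi,\Hi)$ be a representation of $G$ with $|\pi|<\infty$, and let $\nu$ be as in Section 4.
\begin{enumerate}
\item There is an equivalent Hilbert norm for which $Q$ acts unitarily and $|\pi|$ is no larger.
\item The subspace $\Hi^G$ equals $\ker(1-\pi(\nu))$ and has a closed invariant complement.
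\item If $\pi(\nu)$ has eigenvalues tending to $1$, then $\pi$ has almost invariant vectors.
\end{enumerate}
\end{prop}

\begin{pf}
For (1), apply a right invariant mean of the amenable group $Q$ to the function $x\mapsto\Vert\pi(x)v\Vert^2$. The bound persists because $\Vert\pi(xg)v\Vert\leq|\pi|\,\Vert\pi(x)v\Vert$.

For (2), $\Hi$ has an equivalent invariant uniformly convex norm, and $\Hi^G$ has a closed invariant complement (\cite{BFGM}, Propositions 2.3 and 2.6). By strict convexity, a vector fixed by $\pi(\nu)$ is fixed by the support of $\nu$, hence by $G$.

For (3), normalise the eigenvectors $v_i$ in this norm. Uniform convexity gives $\pi(g)v_i-v_i\to0$ in $\nu$-measure. Since $v_i$ is a bounded multiple of $\pi(\nu)v_i$, the orbit maps are equicontinuous. So the convergence is uniform on $G_0$.
\end{pf}

\noindent The last statement is clear for cocompact lattices and is due to Shalom \cite{Sh1} for the others. See \cite{BFGM}, Section 8, for its use in inducing affine actions.

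\begin{prop}[Square integrability of lattices]\label{prop-lattice}
Every lattice $\Gamma$ in $\spg(n,1)$, $n\geq2$, has a Borel fundamental domain whose associated cocycle $\gamma:G\times G/\Gamma\to\Gamma$ has the following property: for each $g\in G$, the word length of $\gamma(g,\cdot)$ belongs to $L^2(G/\Gamma)$.
\end{prop}

\end{document}
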